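\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[OT2,T1]{fontenc}
\usepackage{hyperref}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\length}{length}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ur}{\mathrm{ur}}
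\newcommand{\leg}[2]{\left(\tfrac{#1}{#2}\right)}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\newtheorem*{greenberg}{Greenberg's Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Prescribing Iwasawa $\lambda$-invariants]{Prescribing Iwasawa $\lambda$-invariants of elliptic curves via forms of weight $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
R.~Greenberg showed that his $\mu=0$ conjecture would make the cyclotomic $\lambda$-invariants of elliptic curves over $\Q$ unbounded at each fixed prime $p$, and K.~Matsuno proved this unboundedness for $p\le 7$ and $p=13$.
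We prove it for every prime.
For $p\ge5$ and any $n\ge0$, we find infinitely many elliptic curves with $\mu=0$ and $\lambda=n$.
The vanishing of $\mu$ comes from a Sturm bound in weight $3/2$ which does not grow when a Taylor--Wiles prime is added to the level.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical Remarks}
Fix a prime $p$. Let $\Q_\infty$ be the cyclotomic $\Z_p$-extension of $\Q$, with Galois group $\Gamma$, and let $\Lambda=\Z_p[[\Gamma]]\cong\Z_p[[T]]$.
For an elliptic curve $E/\Q$ with good ordinary reduction at $p$, write $X(E)$ for the Pontryagin dual of $\Sel_{p^\infty}(E/\Q_\infty)$.
This is a torsion $\Lambda$-module \cite{Kato}, so it has Iwasawa invariants $\mu(E)$ and $\lambda(E)$. The second is
\[
\lambda(E)=\rank E(\Q_\infty)+\corank_{\Z_p}\Sha(E/\Q_\infty)[p^\infty].
\]
The following problem goes back to R.~Greenberg \cite[\S5]{Gr}.

\begin{greenberg}
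For fixed $p$, is $\lambda(E)$ unbounded as $E$ runs over the elliptic curves over $\Q$ with good ordinary reduction at $p$?
\end{greenberg}

Progress has been made in the following directions.
\begin{enumerate}[(a)]
\item The sum $\mu(E)+\lambda(E)$ is unbounded. The answer is therefore positive under Greenberg's conjecture that $\mu(E)=0$ whenever $E[p]$ is irreducible; see \cite{Gr}, and \cite{KR} for a statistical version.
\item The answer is positive for $p=3,5$, by means of families with constant mod $p$ representation; see \cite{GV}.
\item Large $\lambda$-invariants occur if elliptic curves are replaced by modular forms; see \cite{Ray}.
\item The strongest unconditional result known to us for elliptic curves is the theorem below; see \cite{Mat}.
\end{enumerate}

\begin{theorem}[Matsuno]\label{thm:matsuno}
Greenberg's Problem has a positive answer for $p\le7$ and for $p=13$.
\end{theorem}

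These are the primes for which $X_0(p)$ has genus zero. For the other primes, what is missing is a proof that $\mu=0$ for the curves in (a).
The recent preprint \cite{mu} obtains $\mu=0$ for a fixed curve at all but finitely many ordinary primes, but here the prime is fixed and the curve varies.
The non-vanishing theorem of K.~Ono and C.~Skinner \cite{OS} also omits a set of primes depending on the curve.
At a given prime, J.~Bruinier \cite{Br} produces many quadratic twists whose central value has minimal valuation, without determining that minimum; see \cite{Pra} on this difficulty.

\subsection{Our results}
We settle Greenberg's Problem at all the remaining primes, and show that every value of $\lambda$ occurs.

\begin{lthm}[Theorem~\ref{thm:main}]\label{thmA}
Let $p\ge5$ be a prime and let $n\ge0$.
There are elliptic curves $E/\Q$ with good ordinary reduction at $p$, having infinitely many different $j$-invariants, such that $\mu(E)=0$ and $\lambda(E)=n$.
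\end{lthm}

Together with Theorem~\ref{thm:matsuno} for $p=2,3$, this gives a positive answer for every prime.
The curves are quadratic twists $E^D$ of curves satisfying the following hypothesis:
\begin{equation}\label{star}\tag{$\star$}
\begin{gathered}
E \text{ is semistable},\quad E\text{ has good reduction at }p\text{ with }a_p(E)\not\equiv0,\pm1 \pmod p,\\
\text{and }\bar\rho\colon G_\Q\to\GL(E[p])\cong\GL_2(\F_p)\text{ is surjective}.
\end{gathered}
\end{equation}
Let $\cT(E)$ be the set of bad primes $\ell$ such that $p$ divides $\ord_\ell\Delta$, where $\Delta$ is the minimal discriminant of $E$.
Let $s_\ell=p^{\ord_p(\ell^{p-1}-1)-1}$ be the number of primes of $\Q_\infty$ above $\ell$.

\begin{lthm}[Theorem~\ref{thm:twists}]\label{thmB}
Let $p\ge5$, let $E$ satisfy \eqref{star}, and let $\cT\subseteq\cT(E)$ be any subset.
For infinitely many square-free $D>0$ prime to $p$, the module $X(E^D)$ is free over $\Z_p$ and
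\[
X(E^D)/pX(E^D)\cong\bigoplus_{\ell\in\cT}\F_p[T]/(T^{s_\ell}).
\]
In particular, $\mu(E^D)=0$ and $\lambda(E^D)=\sum_{\ell\in\cT}s_\ell$.
\end{lthm}

The contribution $s_\ell$ is the one found in \cite{Gr,GV}. The work lies in proving that $\mu=0$ and that nothing else contributes.
Both follow if a certain mod $p$ Selmer group $S_D$ over $\Q$ vanishes.
Supposing that it never does, we construct a newform congruent to $E$ for which one twisted central value is less divisible by $p$ than those of all the small twists.
This contradicts a bound on the first unit coefficient of the associated form of weight $3/2$.

Several ingredients are borrowed. Sturm's bound was applied to indivisibility questions in \cite{KO}, and W.~Zhang \cite{Zh} combined congruent newforms with the main conjecture to lower Selmer ranks.
Our auxiliary primes are those of R.~Ramakrishna \cite{Ram} and of R.~Taylor and A.~Wiles \cite{TW}.
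Controlling a Cassels--Tate pairing by a Frobenius element in a nilpotent extension is familiar from governing fields; see \cite{Sm}.

For the curves in Theorem~\ref{thmA} one can arrange that $\rank E(\Q)+\corank\Sha(E/\Q_\infty)[p^\infty]=n$ (Corollary~\ref{cor:sha}).
We do not know how to separate the two terms.

\begin{problem}
Is the corank of $\Sha(E/\Q_\infty)[p^\infty]$ unbounded for every $p$?
\end{problem}

\subsection*{Organization}
Section~\ref{sec:prelim} collects the facts we need about Selmer groups and modular forms.
Section~\ref{sec:strategy} reduces the problem to the vanishing of $S_D$ and carries out three preparatory steps.
They are combined in Section~\ref{sec:twists} to give Theorem~\ref{thmB}, which is applied to Frey curves in Section~\ref{sec:frey}.

\section{Preliminaries}\label{sec:prelim}

From now on $p\ge5$. We fix embeddings of $\overline\Q$ into $\mathbb C$ and $\overline\Q_p$.
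The resulting prime is denoted by $\fp$, and congruences between algebraic numbers are taken modulo $\fp$.
Until Section~\ref{sec:frey}, $E$ is a curve of conductor $N$ satisfying \eqref{star}, and $V=E[p]$.
The primes in $\cT(E)$ are the bad primes at which $V$ is unramified. Let $N_1$ be the product of the other bad primes.
By level lowering \cite{Ri90}, $N_1>1$.

\subsection{Facts about Selmer groups of quadratic twists}

\begin{definition}
Let $\Sigma_0$ be a finite set of primes containing those dividing $2pN$, and choose signs $\nu_\ell=\pm1$ for $\ell\in\Sigma_0$.
The corresponding \emph{class} $\cC$ is the set of square-free integers $D>0$ with $D\equiv1\pmod4$ and $\chi_D(\ell)=\nu_\ell$ for all $\ell\in\Sigma_0$.
Here $\chi_D$ is the character of $\Q(\sqrt D)$.
\end{definition}

Every class is infinite. For $D$ in a class, put $V_D=V\otimes\chi_D=E^D[p]$.
As a $G_{\Q_p}$-module, $V_D$ has a ramified line $V_D^+$ with unramified quotient $V_D^-$.
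The character $\eta$ of $V_D^-$ satisfies $\eta^2\ne1$, by \eqref{star}. In particular,
\begin{equation}\label{eq:nonanom}
H^0(\Q_p,V_D^-)=0=H^2(\Q_p,V_D^+).
\end{equation}

\begin{definition}
Let $Y$ be a finite $G_\Q$-module with all composition factors isomorphic to $V_D$.
Suppose it has a $G_{\Q_p}$-submodule $Y^+$ such that the composition factors of $Y^+$ are $V_D^+$ and those of $Y^-=Y/Y^+$ are $V_D^-$. Such a submodule is unique.
For a number field $F$, let $\Sel(Y/F)\subseteq H^1(F,Y)$ consist of the classes which are unramified at all $w\nmid p$ and vanish in $H^1(F_w,Y^-)$ for $w\mid p$.
We write $\Sel(Y)=\Sel(Y/\Q)$ and $S_D=\Sel(V_D)$.
\end{definition}

Each local condition for $V_D$ is its own annihilator under the Tate pairing.
A prime $\ell\neq p$ is called \emph{silent} for $V_D$ if $H^0(\Q_\ell,V_D)=0$.
In that case $H^1(\Q_\ell,Y)=0$ for every $Y$ as above, by local duality and the Euler characteristic formula.

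\begin{lemma}\label{lem:parity}
The parity of $\dim S_D$ is constant on a class, and it changes when the sign $\nu_{\ell_0}$ is changed at a single prime $\ell_0\mid N_1$.
\end{lemma}

\begin{proof}
At $p$, our local condition is the Kummer condition of $E^D$, because $p\nmid\#\widetilde{E^D}(\F_p)$.
The same holds at any $\ell\ne p$ where the Tamagawa number is prime to $p$, hence outside $\cT(E)$.
By \cite[Theorem~1.4]{MR}, the parity of $\dim S_D-\dim\Sel_p(E^D/\Q)$ is a sum of local terms, so it depends only on the $\nu_\ell$ with $\ell\in\cT(E)$.
Since $E^D(\Q)[p]=0$, the Cassels pairing and the $p$-parity theorem \cite{DD} show that $(-1)^{\dim\Sel_p(E^D/\Q)}$ is the root number of $E^D$.
This root number is $w(E)\prod_{\ell\mid N}\nu_\ell$.
\end{proof}

\subsection{Facts about newforms of weight two}

\begin{theorem}[Diamond--Taylor]\label{thm:DT}
For each $\ell\ne p$, let $\rho_\ell$ be a $p$-adic lift of $\bar\rho|_{G_{\Q_\ell}}$ with cyclotomic determinant, unramified for almost all $\ell$.
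There is a newform $f$ of weight two, trivial character and level prime to $p$ such that $\bar\rho_f\cong\bar\rho$ and $\rho_f|_{I_\ell}\cong\rho_\ell|_{I_\ell}$ for all $\ell\neq p$.
\end{theorem}

\begin{proof}
See \cite[Theorem~1]{DT}. The character of $f$ is trivial since it is unramified everywhere.
\end{proof}

Such an $f$ is ordinary at $\fp$, because $\bar\rho|_{G_{\Q_p}}$ is reducible \cite[Theorem~2.6]{Ed}.
For a newform $g$, let $\cO$ be the ring of integers in a finite extension of $\Q_p$ containing its coefficients.
Let $\varpi$ be a uniformizer, and let $\val$ be the valuation on $\overline\Q_p$ with $\val(\varpi)=1$.
We write $\Sel(g)$ for the Bloch--Kato Selmer group of the divisible module attached to $g$.
The canonical period $\Omega_g^+$ is the one that makes the plus modular symbol integral and non-zero modulo $\fp$.

\begin{theorem}[Kato, Skinner--Urban]\label{thm:BSD}
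Let $g$ be an ordinary newform of weight two, trivial character and level prime to $p$.
Suppose that $\bar\rho_g$ is irreducible, and is ramified at some prime dividing the level exactly once.
If all the Tamagawa factors of $g$ are trivial, then
\[
\val\bigl(L(g,1)/2\pi i\Omega_g^+\bigr)=\length_\cO\Sel(g),
\]
where both sides may be infinite.
\end{theorem}

\begin{proof}
See \cite[Theorem~B]{Sk}, which rests on \cite{Kato,SU}.
\end{proof}

We also need a standard consequence of Ihara's lemma. Write $u(x)=\mat1x01$.

\begin{lemma}\label{lem:period}
Let $g$ be as in Theorem~\ref{thm:BSD}, with no condition on the Tamagawa factors.
If $D>0$ is square-free, $D\equiv 1\pmod 4$, and $D$ is prime to $p$ and to the level, then $\Omega^+_{g\otimes\chi_D}/\Omega_g^+$ is a $\fp$-adic unit.
\end{lemma}

\begin{proof}
If $\Phi$ is a modular symbol of $g$, then $\sum_{x\bmod D}\chi_D(x)\Phi|u(x/D)$ is $\sqrt D$ times the corresponding symbol of $g\otimes\chi_D$.
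By induction on the primes dividing $D$, it is enough to prove the following.
If $\Phi$ is a non-zero non-Eisenstein eigensymbol for $\Gamma_0(N')$ with values in $\overline\F_p$, and $\ell\nmid2pN'$, then $\sum_x\leg x\ell\Phi|u(x/\ell)\ne0$.

Suppose the sum is zero. Decomposing $\Phi$ under the cyclic group generated by $u(1/\ell)$, we find that $\Phi$ is invariant under $u(1/\ell)$.
Then $\Phi'=\Phi|\mat100\ell$ is invariant under $\Gamma_0(N')\cap\Gamma^0(\ell)$ and $u(1)$, which generate $\Gamma_0(N')$.
The equality $\Phi=\Phi'|\mat\ell001$ is a non-trivial relation between the two degeneracy maps to level $N'\ell$.
This contradicts Ihara's lemma \cite[\S4]{Ri84}.
\end{proof}

\subsection{Facts about forms of weight \texorpdfstring{$3/2$}{3/2}}
Put $e(z)=e^{2\pi iz}$. For $8\mid L$, let $S_{3/2}(L,\omega)$ be Shimura's space of cusp forms of level $L$ and character $\omega$ \cite{Sh}.
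It has a basis whose coefficients are integers of a number field \cite{SS}.
The slash action of $\Gamma_0(4)$ is taken with the theta multiplier.
We write $G=\sum c(n)e(nz)$, with $c(x)=0$ unless $x$ is a positive integer.
For a prime $\ell\nmid L$, the $n$-th coefficient of $T(\ell^2)G$ is
\begin{equation}\label{eq:hecke}
c(\ell^2n)+\omega(\ell)\leg{-n}\ell c(n)+\omega(\ell)^2\ell\,c(n/\ell^2).
\end{equation}
For $q\mid L$, the $n$-th coefficient of $U(q^2)G$ is $c(q^2n)$.
If $L\mid C$, $d>0$ and $ad\equiv1\pmod C$, the transformation law of $G$ can be written as
\begin{equation}\label{eq:trans}
G\Bigl(\frac aC-\frac1{C^2w}\Bigr)=\omega(d)\leg Cd\epsilon_d^{-3}(Cw)^{3/2}\,G\Bigl(w-\frac dC\Bigr),
\end{equation}
where $\epsilon_d=1$ or $i$ according as $d\equiv1$ or $3\pmod 4$.

Let $f$ be a newform of weight two and trivial character.
Let $S_{3/2}(L,\omega;f)$ consist of the forms orthogonal to unary theta series on which $T(\ell^2)$ acts by $\omega(\ell)\leg{-1}\ell a_\ell(f)$ for all $\ell\nmid L$.
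Their Shimura lifts are cusp forms of level $L/2$ belonging to the newform $f\otimes\omega\chi_{-1}$ \cite{Sh,Ci}.

\begin{theorem}[Waldspurger]\label{thm:wald}
Let $\pi$ be the automorphic representation of $f$, and let $\psi$ be the additive character of the adeles with $\psi_\infty=e$.
\begin{enumerate}[\textup{(}i\textup{)}]
\item Let $D_0>0$ be square-free with $L(f\otimes\chi_{D_0},1)\ne0$.
The theta lift $\tilde\pi$ of $\pi\otimes\chi_{D_0}$ with respect to $\psi(D_0\,\cdot)$ is an irreducible cuspidal representation of $\widetilde{\SL}_2$.
It is orthogonal to unary theta series, holomorphic of weight $3/2$, and has a non-zero $D_0$-th Fourier coefficient.
Each $\tilde\pi_v$ depends only on $\pi_v$ and $D_0$.
If $\pi_v$ is the principal series $\pi(\xi,\xi^{-1})$, then $\tilde\pi_v$ is the genuine principal series $\tilde\pi(\xi,\psi_v)$.
The classical forms in $\tilde\pi$ of level $L$ and character $\omega$ lie in $S_{3/2}(L,\omega;f)$.
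\item Let $G\in S_{3/2}(L,\omega;f)$. If $D,D_0>0$ are square-free and prime to $L$, and $D/D_0$ is a square in $\Q_\ell$ for all $\ell\mid L$, then
\[
c(D)^2L(f\otimes\chi_{D_0},1)\,\omega(D_0/D)\sqrt{D_0}=c(D_0)^2L(f\otimes\chi_D,1)\sqrt D.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
For (i), see \cite{Wa91}, the summary in \cite[\S3]{BM}, and the dictionary in \cite{Wa81}. Part (ii) is \cite[Corollaire~2]{Wa81}.
\end{proof}

Finally, we use two facts about forms $F$ of integral weight $k$ with $\fp$-integral coefficients.
\begin{itemize}
\item \emph{Sturm's bound} \cite{St}: if $F$ is a form on $\Gamma_1(M)$ and $F\not\equiv0$, then $F$ has a unit coefficient of index at most $kM^2/12$.
\item \emph{The $q$-expansion principle} \cite[VII, Corollaire~3.12]{DR}: if $F$ is a form on $\Gamma(M)$ and $F\equiv0$, then $F|\gamma\equiv0$ for every $\gamma\in\SL_2(\Z)$ which is upper triangular modulo the $p$-part of $M$.
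\end{itemize}

\section{Strategy}\label{sec:strategy}

The next proposition passes from $\Q$ to $\Q_\infty$.
Its first step is the fixed-point argument for Selmer groups in $p$-extensions, used for Kummer extensions in \cite{KLS}.

\begin{proposition}\label{prop:iwasawa}
Let $D$ belong to a class, and suppose that $S_D=0$.
Let $\cT$ be the set of $\ell\in\cT(E)$ at which $E^D$ has split multiplicative reduction.
Then $X(E^D)$ is free over $\Z_p$, and $X(E^D)/p\cong\bigoplus_{\ell\in\cT}\F_p[T]/(T^{s_\ell})$.
\end{proposition}

\begin{proof}
Let $F$ be a finite layer of $\Q_\infty$.
Since $F/\Q$ is a $p$-extension, we have $H^0(F,V_D)=0$, and $H^0(F_w,V_D^-)=0$ at the prime $w\mid p$.
It is also unramified outside $p$. Inflation-restriction therefore gives $\Sel(V_D/F)^{\Gal(F/\Q)}=S_D=0$.
A $p$-group acting on a non-zero $\F_p$-vector space has a non-zero fixed vector, so $\Sel(V_D/F)=0$.

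Put $A=E^D[p^\infty]$. Define $\Sel'(F)\subseteq H^1(F,V_D)$ by keeping the condition at $p$, and requiring at $w\nmid p$ that the class vanish in $H^1(I_w,A)$.
By \cite[\S2]{Gr} and \eqref{eq:nonanom}, $\Sel_{p^\infty}(E^D/\Q_\infty)[p]=\varinjlim\Sel'(F)$.
The quotient of the new condition at $w$ by the unramified one is $(A^{I_w}/p)^{\Frob_w}$.
The group $A^{I_w}$ is divisible, possibly zero, unless $w$ lies above some $\ell\in\cT(E)$.
In that case the Tate parametrization shows that $A^{I_w}/p$ has order $p$, with $\Frob_\ell$ acting by $a_\ell(E^D)=\pm1$.
The residue degree of $w$ is odd, so the quotient is $\F_p$ for $\ell\in\cT$ and zero otherwise.

Since $\Sel(V_D/F)$ is self-dual and zero, Poitou--Tate duality gives
\[
\Sel'(F)\cong\bigoplus_{\ell\in\cT}\bigoplus_{w\mid\ell}\F_p
\]
as $\Gamma$-modules. The transition maps are injective, and the right side stabilizes at $\bigoplus_{\ell\in\cT}\F_p[T]/(T^{s_\ell})$.
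This module is isomorphic to its dual, which determines $X(E^D)/p$ and shows that $X(E^D)$ is finitely generated over $\Z_p$.
As $E^D(\Q)[p]=0$, it has no non-zero finite submodule \cite[Proposition~4.14]{Gr}, so it is free.
\end{proof}

It remains to find a $D$ with $S_D=0$ in a given class. This requires three steps.
\begin{enumerate}
\item Bound the index of the first unit coefficient of a form of weight $3/2$, uniformly in an auxiliary prime $q$ of the level.
\item Choose $q$ so that a first-order deformation of $V$ ramified at $q$ singles out one twist $D_0$.
\item Realize this deformation by a newform, and compare its twisted central values.
\end{enumerate}

\subsection{Step 1: Locating a unit coefficient}
In this subsection, the coefficients of $G$ are $\fp$-integral elements of a number field.
For an integer $L$ and $\gamma_L=\mat10L1$, write
\[
G^\sharp(y)=(Ly)^{-3/2}G\Bigl(\frac1L-\frac1{L^2y}\Bigr)=(G|\gamma_L)\Bigl(y-\frac1L\Bigr).
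\]
The first lemma is due to Bruinier \cite{Br} in the case of a real character. We include a proof in the generality needed here.

\begin{lemma}\label{lem:bruinier}
Let $G\in S_{3/2}(L,\omega)$ with $G\not\equiv0$.
Let $\ell\nmid pL$ be a prime with $\ell\not\equiv1\pmod p$, and suppose that $T(\ell^2)G=\omega(\ell)\leg{-1}\ell a\,G$ for some $a\not\equiv\pm(\ell+1)$.
Then for each sign $\nu$ there is an $n$ with $\leg n\ell=\nu$ and $c(n)\not\equiv0$.
\end{lemma}

\begin{proof}
Let $G_\nu$ be the part of $G$ supported on $\leg n\ell=\nu$, and suppose that $G_\nu\equiv0$.
With $g$ the quadratic Gauss sum modulo $\ell$, we have $G_\nu(z)=\sum_{x\bmod\ell}b_xG(z+x/\ell)$, where
\[
b_0=\frac{\ell-1}{2\ell},\qquad b_x=\frac{\nu\leg{-x}\ell g-1}{2\ell}\quad(x\ne0).
\]
The $q$-expansion principle applied to $G_\nu^4$ and $\gamma_L$ gives $G_\nu^\sharp\equiv0$.

For $x\ne0$, apply \eqref{eq:trans} at the cusp $(\ell+xL)/L\ell$ with $w=y/\ell^2$.
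The corresponding $d=d_x$ satisfies $d_x\equiv\ell^{-1}\pmod L$ and $\leg{d_x}\ell=\leg{xL}\ell$.
The multiplier is therefore $\zeta\leg x\ell$, for a root of unity $\zeta$ independent of $x$, and
\[
G_\nu^\sharp(y)=b_0\,G\Bigl(y-\frac1L\Bigr)+\zeta\ell^{-3/2}\sum_{x\ne0}b_x\leg x\ell G\Bigl(\frac y{\ell^2}-\frac{d_x}{L\ell}\Bigr).
\]
Both $b_0$ and $\sum_{x\neq0}b_x\leg x\ell=\pm g(\ell-1)/2\ell$ are units.
Comparing coefficients of $e(ny/\ell)$ for integers $n$, we find that $c(\ell n)\equiv0$ if $\ell\nmid n$, and that $c(\ell^2n)\equiv\beta c(n)$ for all $n$, with $\beta$ a constant.

It follows that $c(n)\not\equiv0$ for some $n$ prime to $\ell$.
Put $\delta=\omega(\ell)\leg{-n}\ell$, and let $\theta$ be the eigenvalue of $T(\ell^2)$.
Formula \eqref{eq:hecke} at $n$ and at $\ell^2n$ gives $\theta\equiv\beta+\delta$ and $\theta\beta\equiv\beta^2+\delta^2\ell$.
Hence $\beta\equiv\delta\ell$ and $\theta\equiv\delta(\ell+1)$, contrary to the hypothesis on $a$.
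\end{proof}

In the next lemma, the bound does not depend on $q$.

\begin{lemma}\label{lem:sturm}
Let $8p\mid M$, and let $q\equiv1\pmod M$ be a prime.
Let $\omega=\omega'\chi$, where $\omega'$ is a character modulo $M$ and $\chi$ is a character modulo $q$ of order $p$.
Suppose that $G\in S_{3/2}(Mq,\omega)$ satisfies $G\not\equiv0$ and $U(q^2)G=\alpha G$, where $\alpha$ is a unit and $\alpha^2\not\equiv1$.
Then $c(n)\not\equiv0$ for some $n\le M^2$.
\end{lemma}

\begin{proof}
Form $G^\sharp$ with respect to $\gamma_M$. It has period $q$, so $G^\sharp(y)=\sum_{r\in q^{-1}\Z}\beta(r)e(ry)$.
We put $\beta(r)=0$ for other $r$. Evaluate the identity
\[
q^2\alpha\,G(q^2z)=\sum_{x\bmod q^2}G(z+x/q^2)
\]
at $z=1/M-1/M^2y$. For $x\ne0$, the cusp $1/M+x/q^2$ has denominator $Mq^j$ with $j=1$ or $2$, and its numerator is $1$ modulo $M$.
The multiplier in \eqref{eq:trans} is then $\chi(d)\leg dq^j$. Since $q^2\equiv1\pmod M$, we get
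\[
q^{-1}\alpha\,G^\sharp(y/q^2)=G^\sharp(y)+\sum_{j=1}^2q^{-3j/2}\sum_d\chi(d)\leg dq^jG\Bigl(\frac y{q^{2j}}-\frac d{Mq^j}\Bigr),
\]
where $d$ runs over the classes modulo $Mq^j$ which are $1$ modulo $M$ and prime to $q$.
Write $K_j(n)=\sum_d\chi(d)\leg dq^je(-nd/Mq^j)$. The coefficient of $e(ry/q^2)$ gives
\begin{equation}\label{eq:rec}
q^{-1}\alpha\beta(r)=\beta(r/q^2)+q^{-3/2}c(r)K_1(r)+q^{-3}c(q^2r)K_2(q^2r).
\end{equation}
By induction on $\ord_q r$, every $\beta(r)$ is $\fp$-integral.

Modulo $\fp$ we have $\chi\equiv1$ and $q\equiv1$. Also $\leg{-M}q=1$.
Thus $K_1$ reduces to a quadratic Gauss sum and $K_2$ to a Ramanujan sum:
\[
K_1(n)\equiv e(-n/M)\leg nq\sqrt q,\qquad
K_2(n)\equiv\begin{cases}-e(-n/M)&\text{if }\ord_qn=1,\\0&\text{otherwise.}\end{cases}
\]
Use \eqref{eq:rec} with $r=n$ when $q\nmid n$, and with $r=n/q^2$ and $r=n$ when $\ord_qn=1$. This yields
\[
\beta(n)e(n/M)\equiv\begin{cases}\leg nq\alpha^{-1}c(n)&\text{if }q\nmid n,\\-\alpha^{-2}c(n)&\text{if }\ord_qn=1.\end{cases}
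\]

The matrices $1$ and $\gamma_Mu(x)$, for $x$ modulo $q$, represent the cosets of $\Gamma_1(M)\cap\Gamma_0(q)$ in $\Gamma_1(M)$. Put
\[
H=G+\sum_{x\bmod q}G|\gamma_Mu(x)=\sum_{n\ge1}\bigl(c(n)+q\beta(n)e(n/M)\bigr)e(nz).
\]
When $q^2\nmid n$, the $n$-th coefficient of $H$ is congruent to $c(n)$ times one of the units $1\pm\alpha^{-1}$, $1-\alpha^{-2}$.
Since $c(q^2n)=\alpha c(n)$, some $c(n)$ with $q^2\nmid n$ is a unit. So $H\not\equiv0$.

An element $\gamma\in\Gamma_1(M)$ permutes the summands of $H$ up to values of $\chi$, so $H|\gamma\equiv H$.
Moreover, $H$ is invariant under $\Gamma'=\Gamma_1(M)\cap\Gamma(q)$. Let $I=[\Gamma_1(M):\Gamma']$.
The product of $(H|\gamma)^4$ over $\gamma\in\Gamma'\backslash\Gamma_1(M)$ is a form of weight $6I$ on $\Gamma_1(M)$, congruent to $H^{4I}$.
By Sturm's bound, $H$ has a unit coefficient of index $n\le M^2/8$.
As $n<q^2$, the coefficient $c(n)$ is a unit too.
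\end{proof}

\subsection{Step 2: Choosing the auxiliary primes}
Let $W$ be the module of trace zero endomorphisms of $V$, and let $W^*=\Hom(W,\mu_p)\cong W(1)$.
Call a prime $r\nmid pN$ \emph{nice} if $r\equiv2\pmod p$ and $\bar\rho(\Frob_r)$ has eigenvalues $-2,-1$.
At such a prime $W\cong\F_p(1)\oplus\F_p\oplus\F_p(-1)$, and
\[
H^1(\Q_r,W)=H^1_\ur(\Q_r,W)\oplus H^1(\Q_r,\F_p(1))
\]
is a sum of two lines.
Given a finite set $R$ of nice primes, define local conditions $\cL_\ell\subseteq H^1(\Q_\ell,W)$ as follows.
\begin{itemize}
\item For $r\in R$, let $\cL_r=H^1(\Q_r,\F_p(1))$.
\item Let $\mathfrak b\subset W$ be the stabilizer of $V^+$, and let $\mathfrak n\subset\mathfrak b$ be its nilpotent line.
Let $\cL_p$ be the image of $\ker\bigl(H^1(\Q_p,\mathfrak b)\to H^1(I_p,\mathfrak b/\mathfrak n)\bigr)$.
\item For all other $\ell$, let $\cL_\ell=H^1_\ur(\Q_\ell,W)$.
\end{itemize}
Write $H^1_R(W)$ for the resulting Selmer group.
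The following lemma is a case of Ramakrishna's method \cite{Ram}.

\begin{lemma}\label{lem:nice}
There is a finite set $R$ of nice primes, avoiding any given finite set, such that $H^1_R(W)=0$.
\end{lemma}

\begin{proof}
Since $\eta^2\ne1$, the group $H^1(\Q_p,\mathfrak n)$ is a line, and its image in $H^1(\Q_p,\mathfrak b)$ has dimension $\dim H^0(\Q_p,\mathfrak b)$.
Hence $\dim\cL_p\le1+\dim H^0(\Q_p,W)$.
At the other primes $\dim\cL_\ell=\dim H^0(\Q_\ell,W)$, and $\dim H^0(\mathbb R,W)=1$.
By the Greenberg--Wiles formula, the dual Selmer group is at least as large as $H^1_R(W)$.
So if $x\in H^1_R(W)$ is non-zero, there is a non-zero dual Selmer class $y$.

We have $H^1(\GL_2(\F_p),W^*)=0$, since the centre acts non-trivially.
We also have $H^1(\GL_2(\F_p),W)=0$, since $\mat t001$ acts by $t^{-2}$ on the $H^1$ of the upper unipotent subgroup.
The modules $W$ and $W^*$ are irreducible and not isomorphic, so $(x,y)$ maps $G_{\Q(V)}$ onto $W\oplus W^*$.
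The matrix $\mat{-2}00{-1}$ has the eigenvalue $1$ on both modules.
The Chebotarev theorem now gives infinitely many nice primes $r\notin R$ at which $x$ and $y$ are both locally non-zero.

Let $z\in H^1_{R\cup\{r\}}(W)$. By reciprocity, $z$ is orthogonal to $y$ at $r$, so $z$ is unramified at $r$.
It also lies in $\cL_r$, so it is trivial at $r$.
Thus $H^1_{R\cup\{r\}}(W)$ is a subspace of $H^1_R(W)$ which does not contain $x$. We conclude by induction.
\end{proof}

For the rest of this section, fix such a set $R$, and a class $\cC$ with $R\subset\Sigma_0$ and $\nu_r=1$ for $r\in R$.
The primes of $R$ are then silent for every $V_D$ with $D\in\cC$.
For a cocycle $h\colon G_\Q\to W$, let $V_{D,h}$ be $V_D\oplus V_D$ with the action
\[
g(v,v')=\bigl(gv,\ gv'+h(g)gv\bigr).
\]
It is an extension of $V_D$ by $V_D$. If $h$ is locally trivial at $p$, then $\Sel(V_{D,h})$ is defined and maps to $S_D$.

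\begin{proposition}\label{prop:q}
Let $\cD\subset\cC$ be finite, let $D_0\in\cD$, and suppose that $\dim S_{D_0}$ is even. Let $M\ge1$.
There are infinitely many primes $q\equiv1\pmod{4pM\prod_{D\in\cD}D}$ such that $\bar\rho(\Frob_q)$ has order $3$ and there is a class $h_q\in H^1(\Q,W)$ with the following properties.
\begin{enumerate}[\textup{(}i\textup{)}]
\item It is ramified at $q$, unramified elsewhere, and locally trivial at $\Sigma_0$ and at the primes dividing any $D\in\cD$.
\item $\dim\Sel(V_{D_0,h_q})=\dim S_{D_0}$.
\item $\dim\Sel(V_{D,h_q})=2\dim S_D$ for every other $D\in\cD$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $M'=4pM\prod_{D\in\cD}D$ and $K=\Q(V,\mu_{M'})$.
Since $\SL_2(\F_p)$ is perfect, $\Gal(K/\Q(\mu_{M'}))=\SL_2(\F_p)$.
Its element $-1$ is central in $\Gal(K/\Q)$, so $H^1(\Gal(K/\Q),V_D)=0$ for $D\in\cD$.
By the Chebotarev theorem, a non-zero class in $S_D$ is then locally non-zero somewhere.
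Choose a finite set of primes $\Sigma$, containing $\Sigma_0$ and the primes dividing $M'$, such that each $S_D$ injects into $\bigoplus_{\ell\in\Sigma}H^1(\Q_\ell,V_D)$.
Let $G_\Sigma$ be the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma$ and $\infty$.
Fix $\sigma\in G_\Sigma$ which acts trivially on $\mu_{M'}$, has order $3$ on $V$, and topologically generates a pro-$3$ group.
The space $W^\sigma$ is a line, spanned by $Z$, say.

\medskip\noindent\emph{Cochains.}
Using the Weil pairing, define a symmetric pairing $[\ ,\ ]\colon V_D\times V_D\to W^*$ by $[v,v'](Z')=\langle Z'v,v'\rangle$ for $Z'\in W$.
For each $D\in\cD$, choose cocycles $s_1,s_2,\dots$ representing a basis of $S_D$.
We may assume that $s_i(\sigma)=0$, since $\sigma-1$ is invertible on $V_D$.

The cup product $s_i\cup s_j\in H^2(G_\Sigma,W^*)$ is locally trivial.
At $\ell\ne p$, this holds because both classes are unramified.
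At $p$, it holds because $H^2(\Q_p,V_D^+\otimes V_D^+)=0$.
The locally trivial classes in $H^2(G_\Sigma,W^*)$ are dual to the locally trivial classes in $H^1(G_\Sigma,W)$, and the latter lie in $H^1_R(W)=0$.
So there are cochains $m_{ij}\colon G_\Sigma\to W^*$ with $dm_{ij}=s_i\cup s_j$, that is,
\begin{equation}\label{eq:m}
m_{ij}(gg')=m_{ij}(g)+gm_{ij}(g')-[s_i(g),gs_j(g')].
\end{equation}
For $a,b\in G_\Sigma$ fixing $K$, it follows that
\[
m_{ij}(aba^{-1}b^{-1})=[s_i(b),s_j(a)]-[s_i(a),s_j(b)],
\]
and that $m_{ij}$ is additive on products of such commutators.

\medskip\noindent\emph{The prime.}
The $V_D$ are absolutely irreducible and pairwise non-isomorphic, and $S_D$ injects into $H^1(K,V_D)$.
Hence all the basis cocycles together map $G_K$ onto $\bigoplus_{D\in\cD}V_D^{\dim S_D}$.
Fix $v,v'\in V_{D_0}$ with $\langle Zv,v'\rangle\ne0$.
For $1\le j\le\frac12\dim S_{D_0}$, choose $a_j,b_j$ fixing $K$ such that the cocycles for $D_0$ satisfy $s_{2j-1}(a_j)=v$ and $s_{2j}(b_j)=v'$.
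We require all other values of basis cocycles at $a_j$ and $b_j$ to be zero.
Put $\tau=\prod_ja_jb_ja_j^{-1}b_j^{-1}$. Then
\begin{equation}\label{eq:matrix}
\text{the matrix }\bigl(m_{ij}(\tau)(Z)\bigr)_{i,j}\text{ is invertible for }D=D_0\text{ and zero for }D\ne D_0.
\end{equation}

Take a finite quotient of $G_\Sigma$ through which the following factor: the action on $K$, all the $s_i$ and $m_{ij}$, and cocycles representing $H^1(G_\Sigma,W^*)$.
Let $q\notin\Sigma$ be a prime having a Frobenius element with the same image as $\tau\sigma$ in this quotient.
Then $q\equiv1\pmod{M'}$, the matrix $\bar\rho(\Frob_q)$ has order $3$, and $q$ is silent for each $V_D$.

A cocycle with values in $W^*$ vanishes on $\tau$, and it is a coboundary on the pro-$3$ group generated by $\sigma$.
So every class in $H^1(G_\Sigma,W^*)$ is trivial at $q$.
By Poitou--Tate duality, there is a class $h_q\in H^1(G_{\Sigma\cup\{q\}},W)$ which is ramified at $q$ and locally trivial at $\Sigma$.
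This gives (i). Let $h$ be a cocycle representing $h_q$.

Each $s_i$ vanishes on $\tau\sigma$, hence on the decomposition group at $q$.
By \eqref{eq:m}, $m_{ij}$ restricts there to an unramified cocycle, with value $m_{ij}(\tau)+m_{ij}(\sigma)$ at Frobenius.
It is also a cocycle on the group generated by $\sigma$, so $m_{ij}(\sigma)\in(\sigma-1)W^*$, which annihilates $Z$.
Evaluation at Frobenius and at $Z$ identifies $H^1_\ur(\Q_q,W^*)$ with $\mu_p$.
Since $h$ is ramified at $q$, local duality shows that
\begin{equation}\label{eq:atq}
\text{the matrix of Tate pairings }\langle h,m_{ij}\rangle_q\text{ is a non-zero multiple of the matrix in \eqref{eq:matrix}}.
\end{equation}

\medskip\noindent\emph{The Selmer groups.}
The extension $V_{D,h}$ splits locally at $\Sigma$, and $q$ is silent.
So the kernel of $\Sel(V_{D,h})\to S_D$ is $S_D$, and it remains to find the image.
Let $s,s'$ be linear combinations of the $s_i$, and let $m$ be the corresponding combination of the $m_{ij}$, so that $dm=s\cup s'$.

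A cochain $(s,t)$ with values in $V_{D,h}$ is a cocycle if and only if $dt=-h\cup s$.
The class of $h\cup s$ in $H^2(G_{\Sigma\cup\{q\}},V_D)$ is locally trivial, so it is zero by duality and the choice of $\Sigma$.
Thus such a $t$ exists.
For $\ell\in\Sigma$, write $h=dZ_\ell$ on $G_{\Q_\ell}$, with $Z_\ell\in W$.
The local splitting $(v,v')\mapsto(v,v'+Z_\ell v)$ sends $(s,t)$ to $(s,t_\ell)$, where $t_\ell=t+Z_\ell s$.
We may alter $t$ by any cocycle on $G_{\Sigma\cup\{q\}}$.
By Poitou--Tate duality, $s$ therefore lifts to $\Sel(V_{D,h})$ if and only if $\sum_{\ell\in\Sigma}\langle t_\ell,s'\rangle_\ell=0$ for all $s'$.

The cochain $t\cup s'-h\cup m$, with values in $\mu_p$, is a global $2$-cocycle.
At $\ell\in\Sigma$ it equals $t_\ell\cup s'-d(Z_\ell\cup m)$, and at $q$ it equals $-h\cup m$.
Its local invariants sum to zero, so
\[
\sum_{\ell\in\Sigma}\langle t_\ell,s'\rangle_\ell=\langle h,m\rangle_q.
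\]
By \eqref{eq:matrix} and \eqref{eq:atq}, the image of $\Sel(V_{D,h})\to S_D$ is zero for $D=D_0$ and is all of $S_D$ otherwise.
This proves (ii) and (iii).
\end{proof}

\subsection{Step 3: Comparing central values}
Let $q\notin\Sigma_0$ be a prime such that $q\equiv1\pmod p$ and $\bar\rho(\Frob_q)$ has order $3$.
We apply Theorem~\ref{thm:DT} with the following local lifts:
\begin{itemize}
\item the Tate module of $E$ at the primes dividing $N_1$;
\item a ramified lift of Steinberg type at the primes of $R$;
\item at $q$, a sum of two characters whose restrictions to inertia have order $p$;
\item unramified lifts elsewhere.
\end{itemize}
We call a resulting newform $f$ a \emph{lift of type $q$}. Its level is $N_1q^2\prod_{r\in R}r$.
At $q$ it is a principal series $\pi(\xi,\xi^{-1})$, with $\xi$ of order $p$ on the units.
Its Steinberg components are determined by $\bar\rho$: we have $a_\ell(f)=a_\ell(E)$ for $\ell\mid N_1$, and $a_r(f)=-1$ for $r\in R$.
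Put
\[
\mathsf L(D)=L(f\otimes\chi_D,1)/2\pi i\Omega_f^+.
\]

\begin{proposition}\label{prop:values}
Let $\cD$, $D_0$ and $q$ be as in Proposition~\ref{prop:q}, and let $f$ be a lift of type $q$.
There is an integer $\kappa\ge1$ such that
\[
\val\mathsf L(D_0)=\kappa\dim S_{D_0},\qquad\val\mathsf L(D)\ge(\kappa+1)\dim S_D\quad\text{for }D\in\cD\smallsetminus\{D_0\}.
\]
\end{proposition}

\begin{proof}
Enlarge $\cO$ to contain a primitive $p$-th root of unity $\zeta$, and let $k$ be its residue field.
Let $\kappa\le\val(p)$ be maximal such that $\rho_f\bmod\varpi^\kappa$ is isomorphic to $\bar\rho\otimes\cO/\varpi^\kappa$.
An element of $I_q$ has the eigenvalue $\zeta$, so $\kappa\le\val(1-\zeta)<\val(p)$.
Thus $\cO/\varpi^{\kappa+1}=k[\varpi]/(\varpi^{\kappa+1})$. In a suitable basis,
\[
\rho_f\equiv(1+\varpi^\kappa h)\bar\rho\pmod{\varpi^{\kappa+1}}
\]
for a cocycle $h$ with values in $W\otimes k$. Its class is non-zero, by the maximality of $\kappa$.

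\medskip\noindent\emph{Claim:} The class of $h$ lies in $\cL_\ell\otimes k$ for all $\ell\ne q$.

\medskip\noindent\emph{Justification:}
This is clear where $\rho_f$ is unramified.
At $p$, the ordinary line of $\rho_f$ reduces to $V^+\otimes\cO/\varpi^\kappa$ modulo $\varpi^\kappa$.
After changing $h$ by a coboundary, it therefore takes values in $\mathfrak b\otimes k$ on $G_{\Q_p}$.
Its diagonal part vanishes on $I_p$, because the quotient by the ordinary line is unramified.

At $\ell\mid N_1$, a generator of tame inertia acts by $1+B$ with $B^2=0$.
Write $B\equiv B_0+\varpi^\kappa B_1$, where $B_0\ne0$ is the reduction of $B$.
Then $B_0B_1+B_1B_0=0$, which means that $B_1\in[W\otimes k,B_0]$. So $h$ is a coboundary on $I_\ell$.

At $r\in R$, Frobenius has the eigenvalues $-r$ and $-1$ exactly.
A non-zero component of $h$ in $H^1_\ur$ would change its trace modulo $\varpi^{\kappa+1}$, since $r\not\equiv1\pmod p$.
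This proves the claim.

\medskip
The quotient $H^1(\Q_q,W)/H^1_\ur(\Q_q,W)$ is a line.
Subtracting a multiple of $h_q$ from $h$, we therefore obtain an element of $H^1_R(W)\otimes k=0$.
So the class of $h$ is a non-zero multiple of $h_q$.
Let $A_D$ be the divisible module attached to $f\otimes\chi_D$. As $k[G_\Q]$-modules,
\begin{equation}\label{eq:decomp}
A_D[\varpi^\kappa]\cong(V_D\otimes k)^\kappa,\qquad
A_D[\varpi^{\kappa+1}]\cong(V_D\otimes k)^{\kappa-1}\oplus(V_{D,h_q}\otimes k).
\end{equation}

The primes in $R\cup\{q\}$ are silent, and at every other $\ell\ne p$ the group $A_D^{I_\ell}$ is divisible.
So all Tamagawa factors are trivial, and the Bloch--Kato condition at $\ell\neq p$ induces the unramified condition on $A_D[\varpi^j]$.
At $p$, \eqref{eq:nonanom} shows that the Bloch--Kato condition is the image of the divisible group $H^1(\Q_p,A_D^+)$, and that it induces our condition on $A_D[\varpi^j]$.
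Since $H^0(\Q,A_D)=0$, we obtain $\Sel(f\otimes\chi_D)[\varpi^j]=\Sel(A_D[\varpi^j])$ for all $j$.

Now combine \eqref{eq:decomp} with Proposition~\ref{prop:q}.
For $D=D_0$, the $\varpi^\kappa$-torsion and the $\varpi^{\kappa+1}$-torsion of the Selmer group both have length $\kappa\dim S_{D_0}$, so the whole group has this length.
For $D\ne D_0$, the $\varpi^{\kappa+1}$-torsion has length $(\kappa+1)\dim S_D$.
Theorem~\ref{thm:BSD} applies to $f\otimes\chi_D$ because $N_1>1$. Together with Lemma~\ref{lem:period}, it completes the proof.
\end{proof}

\begin{lemma}\label{lem:form}
Let $D_0\in\cC$. There is an integer $M_0$, divisible by $8$ and with all prime factors in $\Sigma_0$, with the following property.
Let $f$ be a lift of type $q$, where $q\equiv1\pmod{M_0D_0}$, and suppose that $L(f\otimes\chi_{D_0},1)\ne0$.
Then there is a form $G\in S_{3/2}(M_0q,\omega'\chi;f)$ with coefficients in a number field such that:
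\begin{enumerate}[\textup{(}i\textup{)}]
\item $\omega'$ is a character modulo $M_0$, and $\chi$ is a character modulo $q$ of order $p$;
\item $c(D_0)\ne0$;
\item $U(q^2)G=\alpha G$, where $\alpha$ reduces to a primitive cube root of unity.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde\pi$ be as in Theorem~\ref{thm:wald}(i).
At infinity we take the lowest weight vector.
At each prime $\ell$ we choose a vector fixed by $u(\Z_\ell)$ on which the $\psi_\ell(D_0\,\cdot)$-Whittaker functional is non-zero, as follows.
\begin{itemize}
\item If $\ell\mid N_1$ or $\ell\in R$, then $\tilde\pi_\ell$ does not depend on $q$ or $f$. Fix one such vector once and for all.
\item If $\ell=q$, or if $\ell=2\nmid N_1$, then $\tilde\pi_\ell$ is a principal series.
Take the function supported on $\widetilde B\mat0{-1}10u(\Z_\ell)$ which is right invariant under $u(\Z_\ell)$, where $\widetilde B$ is the Borel subgroup. Its Jacquet integral is non-zero.
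For $\ell=2$, its restriction to the maximal compact subgroup does not depend on the unramified inducing character, so its level does not depend on $f$.
For $\ell=q$, it transforms under the Iwahori subgroup by $\xi^{\pm1}|_{\Z_q^\times}$, a character of order $p$.
\item At the other primes, take the spherical vector. The functional is non-zero on it because $\ord_\ell D_0\le1$.
\end{itemize}
By the uniqueness of Whittaker functionals, the tensor product is a classical form with $c(D_0)\ne0$.
Its level is $\Gamma_1(M_0)\cap\Gamma_0(q)$, with $M_0$ independent of $q$ and $f$, and it has a character $\chi$ of order $p$ at $q$.
One of its components under the diamond operators modulo $M_0$ satisfies (i) and (ii).
The space $S_{3/2}(M_0q,\omega'\chi;f)$ has a basis defined over a number field, so we may take $G$ to be defined over one.

The newform $\phi=f\otimes\omega'\chi\chi_{-1}$ has level dividing $M_0q/2$, and its character is ramified at $q$.
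So $U_q$ acts by the scalar $a_q(\phi)$ on all forms of level $M_0q/2$ belonging to $\phi$.
The Shimura lifts, indexed by the square-free integers, are jointly injective and carry $U(q^2)$ to $U_q$.
Hence $U(q^2)G=a_q(\phi)G$.
Finally $\chi\equiv1$ and $\omega'\chi_{-1}(q)=1$, so $a_q(\phi)$ reduces to an eigenvalue of $\bar\rho(\Frob_q)$.
This matrix has order $3$ and determinant $1$, which gives (iii).
\end{proof}

\section{Iwasawa invariants of the twists \texorpdfstring{$E^D$}{E\^{}D}}\label{sec:twists}

We now put the three steps together.

\begin{proposition}\label{prop:vanish}
Let $\cC$ be a class on which $\dim S_D$ is even. Then $S_D=0$ for infinitely many $D\in\cC$.
\end{proposition}

\begin{proof}
Any finite set of $D$ can be removed by imposing signs at further primes, so it suffices to find one $D$.
Choose $R$ as in Lemma~\ref{lem:nice}, disjoint from $\Sigma_0$.
Shrink $\cC$ by adding $R$ to $\Sigma_0$, with $\nu_r=1$ for $r\in R$.
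Let $D_0\in\cC$ minimize $\dim S_D$, and suppose for a contradiction that $d_0=\dim S_{D_0}>0$.

Let $M_0$ be given by Lemma~\ref{lem:form}, and put $P=4\prod_{\ell\in\Sigma_0}\ell$.
Since $\bar\rho$ is surjective, there is a prime $\ell_1\nmid PD_0$ with $\ell_1\equiv2$ and $a_{\ell_1}(E)\equiv0\pmod p$. Put
\[
M=M_0P^2\ell_1^2,\qquad\cD=\{D\in\cC:D\le M^2\}\cup\{D_0\}.
\]
None of these choices involves $q$.
Now choose $q>M^2$ by Proposition~\ref{prop:q}, and let $f$ be a lift of type $q$.
By Proposition~\ref{prop:values} and the minimality of $d_0$,
\[
\val\mathsf L(D)\ge(\kappa+1)d_0>\kappa d_0=\val\mathsf L(D_0)\qquad\text{for all }D\in\cD\smallsetminus\{D_0\}.
\]
In particular $\mathsf L(D_0)\ne0$, so Lemma~\ref{lem:form} provides a form $G=\sum c(n)e(nz)$.
For $D\in\cD$, the ratio $D/D_0$ is a square in $\Q_\ell$ for every $\ell\in\Sigma_0\cup\{q\}$.
Theorem~\ref{thm:wald}(ii) therefore gives
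\begin{equation}\label{eq:gap}
\val c(D)>\val c(D_0)\qquad\text{for all }D\in\cD\smallsetminus\{D_0\}.
\end{equation}

Let $G_1$ be the part of $G$ supported on the integers $Dm^2$, where $D\in\cC$ and $m$ is prime to $P$.
It is a linear combination of twists of $G$ by real characters modulo $P$, so it has level $M_0P^2q$ and the same character as $G$.
It has the same eigenvalues as $G$ under $T(\ell_1^2)$ and $U(q^2)$, and it is non-zero because $c(D_0)\neq0$.
Scale $G$ so that $G_1$ is $\fp$-integral and $G_1\not\equiv0$. Then $\val c(D_0)\ge0$.

Let $G_2$ be the part of $G_1$ supported on $\leg n{\ell_1}=-\leg{D_0}{\ell_1}$.
Since $a_{\ell_1}(f)\equiv0\not\equiv\pm3\equiv\pm(\ell_1+1)$, Lemma~\ref{lem:bruinier} shows that $G_2\not\equiv0$.
The form $G_2$ has level $Mq$ and satisfies $U(q^2)G_2=\alpha G_2$.
By Lemma~\ref{lem:sturm}, it has a unit coefficient $c(Dm^2)$ with $Dm^2\le M^2$.

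Here $D\in\cD$, and $D\ne D_0$ by the condition at $\ell_1$.
As $m$ is prime to $M_0q$, the recursion \eqref{eq:hecke} shows that $c(Dm^2)$ is $c(D)$ times an algebraic integer.
So $\val c(D)\le0\le\val c(D_0)$, which contradicts \eqref{eq:gap}.
\end{proof}

This yields Theorem~\ref{thmB}.

\begin{theorem}\label{thm:twists}
Let $E$ satisfy \eqref{star} and let $\cT\subseteq\cT(E)$.
For infinitely many square-free $D>0$ prime to $p$, the module $X(E^D)$ is free over $\Z_p$ and $X(E^D)/p\cong\bigoplus_{\ell\in\cT}\F_p[T]/(T^{s_\ell})$.
\end{theorem}

\begin{proof}
Choose a class with $\nu_\ell=a_\ell(E)$ for $\ell\in\cT$ and $\nu_\ell=-a_\ell(E)$ for $\ell\in\cT(E)\smallsetminus\cT$.
For $D$ in this class, the primes of $\cT(E)$ at which $E^D$ is split are exactly those of $\cT$.
By Lemma~\ref{lem:parity}, we may choose the sign at a prime dividing $N_1$ so that $\dim S_D$ is even.
The result follows from Propositions~\ref{prop:vanish} and \ref{prop:iwasawa}.
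\end{proof}

\section{Frey curves and Greenberg's Problem}\label{sec:frey}

To finish, we need curves satisfying \eqref{star} for which $\cT(E)$ is large.

\begin{lemma}\label{lem:frey}
Let $\ell_1,\dots,\ell_n$ be distinct primes not dividing $2p$.
There are curves $E$ satisfying \eqref{star}, with infinitely many $j$-invariants, such that $\ell_1,\dots,\ell_n\in\cT(E)$.
\end{lemma}

\begin{proof}
Put $b=32(\ell_1\cdots\ell_n)^p$. For $a\equiv-1\pmod4$ prime to $b$, consider
\[
E\colon y^2=x(x-a)(x+b).
\]
By \cite[\S4.1]{Se87}, this curve is semistable, $\Delta=2^{-8}(ab(a+b))^2$, and $E[p]$ is irreducible.
We have $\ord_{\ell_i}\Delta=2p$, so $\ell_i\in\cT(E)$.
Since $\ord_2\Delta=2$, the image of $\bar\rho$ contains an element of order $p$.
Hence $\bar\rho$ is surjective \cite[Proposition~15]{Se72}.

At most $(p-1)/2$ of the $p-2$ Legendre parameters in $\F_p$ are supersingular.
So we can fix $a$ modulo $p$ so that $E$ has good ordinary reduction at $p$.
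Because of the rational $2$-torsion, $a_p(E)\equiv p+1\pmod4$.
If $a_p(E)\equiv\pm1\pmod p$, then this even integer has absolute value at least $p-1$.
The Hasse bound then forces $p=5$ and $a_5(E)=\pm4$, which is not $2$ modulo $4$.
Thus \eqref{star} holds. As $a$ varies, $j(E)$ takes infinitely many values.
\end{proof}

We arrive at Theorem~\ref{thmA}.

\begin{theorem}\label{thm:main}
For every prime $p\ge5$ and every $n\ge0$, there are elliptic curves $E/\Q$ with good ordinary reduction at $p$, having infinitely many different $j$-invariants, such that $\mu(E)=0$ and $\lambda(E)=n$.
\end{theorem}

\begin{proof}
By Dirichlet's theorem, there are distinct primes $\ell_1,\dots,\ell_n\nmid2p$ with $\ell_i^{p-1}\not\equiv1\pmod{p^2}$, that is, with $s_{\ell_i}=1$.
Apply Theorem~\ref{thm:twists} to the curves of Lemma~\ref{lem:frey}, with $\cT=\{\ell_1,\dots,\ell_n\}$.
Twisting by $D$ prime to $p$ preserves the $j$-invariant and good ordinary reduction at $p$.
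\end{proof}

\begin{corollary}\label{cor:sha}
Let $E$ be one of the curves just constructed.
Its $p$-adic $L$-function has $\mu$-invariant zero and exactly $n$ zeros in the open unit disc, counted with multiplicity. Moreover,
\[
\rank E(\Q)+\corank_{\Z_p}\Sha(E/\Q_\infty)[p^\infty]=n.
\]
\end{corollary}

\begin{proof}
The first assertion follows from the main conjecture \cite[Theorem~A]{Sk}, which applies because $E$ is multiplicative at $2$ and $E[p]$ is ramified there.
Since every $s_{\ell_i}$ is $1$, a generator of $\Gamma$ acts on $X(E)\cong\Z_p^n$ by a matrix congruent to $1$ modulo $p$.
No root of unity other than $1$ is an eigenvalue of such a matrix.
Hence $\rank E(\Q_\infty)=\rank E(\Q)$, and the second assertion follows from $\lambda(E)=n$.
\end{proof}

\end{document}
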